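\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Con}[equation]{Conjecture}
\newtheorem{Pro}[equation]{Proposition}
\newcommand{\RR}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\Sp}{\mathbf S}
\newcommand{\nn}{\mathbf n}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}

\title[Gradient conjectures for the arrival time]{Gradient conjectures for the arrival time without $C^2$ regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Thom's gradient conjecture for every solution of the arrival time equation in $\RR^4$, and the {\L}ojasiewicz inequalities for every solution in $\RR^3$. In particular, a mean convex flow of surfaces has finitely many singular times. In all dimensions, we prove the Arnold--Thom conjecture for every flow line that is not asymptotic to an algebraic cone of positive codimension in the axis of the singularity.

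These results come from a strong unique continuation theorem at cylindrical singularities.
\end{abstract}

\maketitle

\section{Introduction}

Near any point $p$, a real analytic function $f$ satisfies the two \emph{{\L}ojasiewicz inequalities}, \cite{L}: for some $\beta>1$, $\beta'>0$ and $C$,
\begin{equation}\label{e:loj}
|f-f(p)|\le C\,|\nabla f|^{\beta},\qquad \operatorname{dist}(\cdot,\{f=f(p)\})^{\beta'}\le C\,|f-f(p)| .
\end{equation}
The first one forces a gradient flow line $\gamma$ with a limit point to converge. Thom and Arnold, \cite{A}, asked how it converges.

\begin{Con}[Thom]
If $p$ is a limit point of $\gamma$, then $\gamma$ converges to $p$ and the secants $\frac{\gamma-p}{|\gamma-p|}$ converge.
\end{Con}

\begin{Con}[Arnold--Thom]
The unit tangents $\frac{\gamma'}{|\gamma'|}$ converge as well.
\end{Con}

For analytic functions, the first was proved by Kurdyka, Mostowski and Parusi\'nski, \cite{KMP}, and the second is open. We study both for the \emph{arrival time}. This is the viscosity solution of
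\begin{equation}\label{e:arr}
|\nabla u|\,\operatorname{div}\left(\frac{\nabla u}{|\nabla u|}\right)=-1
\end{equation}
that is constant on the boundary of a smooth compact domain in $\RR^{n+1}$ with positive mean curvature. Its level sets $M_t$ move by mean curvature flow (MCF), and its critical points are the singularities. Each singularity has a unique tangent cylinder $\RR^k\times\Sp^{n-k}$, with $0\le k\le n-1$. We call $\RR^k$ the \emph{axis}. A \emph{flow line} is a nonconstant solution of $\gamma'=\nabla u(\gamma)$ on $[0,\infty)$.

Colding and Minicozzi, \cite{CM4}, proved the Arnold--Thom conjecture when $u$ is $C^2$. They conjectured that it holds for all solutions, together with \eqref{e:loj}. Lee and Zhu, \cite{LZ}, proved the Arnold--Thom conjecture at singularities with $k=1$, and hence in $\RR^3$, and at singularities all of whose limit flows are cylinders. Our first theorem applies at every singularity of every solution.

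\begin{Thm}\label{t:main}
To each critical point $p$ there is associated a real algebraic cone $Z_p$ in the axis, either equal to $\{0\}$ or of dimension less than $k$. Each flow line $\gamma$ with limit point $p$ satisfies one of the following:
\begin{enumerate}
\item[(a)] $\gamma$ has finite length, converges to $p$, and its unit tangents converge.
\item[(b)] Whenever $\gamma(s_i)\to p$, the secants $\frac{\gamma(s_i)-p}{|\gamma(s_i)-p|}$ accumulate only on $Z_p$.
\end{enumerate}
If $Z_p=\{0\}$, then (a) always holds and $u$ satisfies \eqref{e:loj} near $p$. We have $Z_p=\{0\}$ if $u$ is $C^2$, if $k\le1$, or if $p$ is nondegenerate in the sense of \cite{SX}.
\end{Thm}

When $Z_p\neq\{0\}$, it is the critical set of a homogeneous polynomial $P$, which is the leading term of $u$ along the axis. In low dimensions this is enough to settle two of the conjectures.

\begin{Thm}\label{t:R4}
Thom's gradient conjecture holds for every solution of \eqref{e:arr} in $\RR^4$. More generally, it holds in $\RR^{n+1}$ for every flow line that has a limit point $p$ with $k\le2$. The unit tangents also converge, unless the limit of the secants is one of finitely many directions determined by $p$.
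\end{Thm}

\begin{Thm}\label{t:R3}
Suppose that $n=2$ or, more generally, that $k\le1$ at every critical point. Then $u$ satisfies both {\L}ojasiewicz inequalities near every point. The critical set consists of finitely many points and finitely many closed real analytic curves. In particular, the flow has finitely many singular times.
\end{Thm}

Theorem \ref{t:R4} applies to three-convex flows and Theorem \ref{t:R3} to two-convex flows. Together with \cite{LZ}, Theorem \ref{t:R3} completes the conjecture of \cite{CM4} in $\RR^3$. Its description of the singular set had been conjectured; see \cite{W1}. Finiteness was known under rotational symmetry, \cite{AAG}, for generic flows, \cite{DHS}, and under hypotheses on the singular set, \cite{Z}. It can fail in smooth non-Euclidean metrics, \cite{Ts}.

We do not prove the full conjecture of \cite{CM4}. At points where $Z_p\ne\{0\}$, we leave open \eqref{e:loj} and the convergence of tangents in case (b). When $k\ge3$, we also leave open the convergence of $\gamma$ and of its secants in that case.

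The main ingredient is Theorem \ref{t:struct} below. It says that either the flow collapses along a whole analytic $k$-manifold at one instant, or $u$ vanishes to finite order along the axis. Huang and Zhao, \cite{HZ}, proved unique continuation for global graphs over a cylinder and showed that it can fail for local graphs. Here the axis may be curved, and the graphical region may shrink. We extend the flow holomorphically along the axis and construct a holomorphic prediction of the time when each cross-section disappears. The prediction changes so little from one scale to the next that its frequency stays bounded.

\section{{\L}ojasiewicz inequalities for the arrival time}

Fix a critical point $p$. Normalize so that $p=0$ and $u(0)=0$, and write points as $q=(x,y)\in\RR^k\times\RR^{m+1}$, where $m=n-k$ and $\RR^k$ is the axis. Set $\cC=\RR^k\times\Sp^m_{\sqrt{2m}}$. The rescaled MCF is $\Sigma_\tau=|t|^{-1/2}M_t$ with $t=-e^{-\tau}$. We use the following known facts.

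\begin{enumerate}
\item[(F1)] (\cite{CM1}, \cite{CM2}.) The function $u$ is twice differentiable everywhere, with bounded Hessian. Off the critical set it is smooth and $H=1/|\nabla u|$. Moreover, $\nabla u=(0,-y/m)+o(|q|)$, and $\Sigma_\tau\to\cC$ smoothly on compact sets.

\item[(F2)] (\cite{W2}, \cite{W3}, \cite{HK}.) If $q_i\to0$, $r_i\to0$ and $|\nabla u(q_i)|\le Cr_i$, then a subsequence of $r_i^{-2}(u(q_i+r_i\,\cdot)-u(q_i))$ converges in $C^1_{loc}$, and smoothly where the limit has nonzero gradient. We call the limit a \emph{blow-up}. Its superlevel sets are convex. They form an ancient flow whose blow-down is a multiplicity one shrinking cylinder or sphere.

\item[(F3)] (\cite{H2}, \cite{St}.) By Huisken's monotonicity formula, the entropy of a blow-up is at most the Gaussian area $F(\cC)$. The value $F(\cC)$ increases strictly with $k$. In particular, $k$ is upper semicontinuous on the critical set.

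\item[(F4)] (\cite{SX} and \cite[Theorem 1.4]{SWX}.) Let $k\ge1$, and let $v$ be the graph function of $\Sigma_\tau$ over $\cC$. In the Gaussian $L^2$ norm, either $v=O(e^{-c\tau})$ for some $c>0$, or
\begin{equation}\label{e:normal}
v=\frac{\sqrt{2m}}{4\tau}\left(|\Pi_0x|^2-2\operatorname{rank}\Pi_0\right)+o(\tau^{-1})
\end{equation}
for a nonzero orthogonal projection $\Pi_0$ of $\RR^k$. By interior parabolic estimates, the same holds smoothly on compact sets. The point is \emph{nondegenerate} if \eqref{e:normal} holds and $\Pi_0$ is the identity.
\end{enumerate}

\begin{Lem}\label{l:split}
If a superlevel set of a blow-up contains a $k$-plane, then the blow-up is $-|y|^2/2m$, up to a rigid motion and an additive constant.
\end{Lem}

\begin{proof}
By convexity, the earlier superlevel sets split off this plane. The blow-down therefore has at least $k$ flat directions, and (F3) allows no more. So the flow is the product of $\RR^k$ with a compact convex flow whose blow-down is a sphere. That flow ends at a round point, \cite{H1}, \cite{GH}. By the monotonicity formula, it is a shrinking sphere.
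\end{proof}

The next theorem is proved in Sections \ref{s:tube}--\ref{s:proof}.

\begin{Thm}\label{t:struct}
There are $\sigma>0$ and $C$ so that one of the following holds near $0$.
\begin{enumerate}
\item[(I)] The critical set is a real analytic graph $y=c(x)$ on which $u=0$, and
\[
|\nabla_xu|\le C|q|^\sigma|\nabla u|,\qquad |u|\le C|\nabla u|^2 .
\]
\item[(II)] There is a nonzero homogeneous polynomial $P$ on $\RR^k$ of degree $N\ge3$ with
\begin{align}
|\nabla_xu-\nabla P(x)|&\le C|q|^\sigma\left(|x|^{N-1}+|\nabla u|\right),\label{e:II1}\\
|u|&\le C\left(|x|^{N-\frac12}+|\nabla u|^2\right).\label{e:II2}
\end{align}
\item[(III)] Equation \eqref{e:normal} holds and, with $P=\frac14|\Pi_0x|^2$ and $N=2$,
\begin{equation}\label{e:III}
\nabla_xu=\frac{\nabla P(x)+o(|x|)}{|\log|x||}\qquad\text{as }q\to0\text{ and }|y|/|x|\to0 .
\end{equation}
\end{enumerate}
Case (III) is the one obtained whenever \eqref{e:normal} holds.
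\end{Thm}

The degenerate neckpinches of Angenent and Vel\'azquez, \cite{AV}, are models for (II). Set $Z_p=\{0\}$ in case (I), and $Z_p=\{\nabla P=0\}$ in the other two cases.

Clearly $Z_p=\{0\}$ if $k\le1$ or if $p$ is nondegenerate. By (F1), critical points tending to $0$ have $|y|=o(|x|)$. In cases (II) and (III), their directions therefore accumulate only on $Z_p$. If $u$ is $C^2$, then the critical set is a $k$-manifold tangent to the axis, \cite{CM3}, so we are in case (I).

\begin{Pro}\label{p:loj}
If $Z_p=\{0\}$, then $u$ satisfies \eqref{e:loj} near $p$. In cases (II) and (III), $p$ is also an isolated critical point.
\end{Pro}

\begin{proof}
Isolation follows from the previous paragraph. In case (I), the gradient inequality holds with $\beta=2$. In case (II), $|\nabla P|\ge c|x|^{N-1}$, so \eqref{e:II1} gives $|x|^{N-1}\le C|\nabla u|$. Then \eqref{e:II2} gives the gradient inequality with $\beta=(N-\frac12)/(N-1)$. In case (III), (F1) and \eqref{e:III} give $|\nabla u|\ge c|q|/|\log|q||$, while $|u|\le C|q|^2$. So any $\beta\in(1,2)$ works.

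For the second inequality, follow the gradient line through $q$ toward the level $0$. It gets there within length $C\int_0^{|u(q)|}t^{-1/\beta}dt=C|u(q)|^{1-1/\beta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:R3}]
The inequalities are trivial at regular points, and Proposition \ref{p:loj} applies at all critical points. The critical set is compact. Near each of its points, it is a single point or an analytic curve on which $u$ is constant. The remaining claims follow.
\end{proof}

\section{Reducing the gradient conjectures to Theorem \ref{t:struct}}

Since $\nabla u$ is Lipschitz, a flow line consists of regular points, and its limit points are critical.

\subsection{Cylindrical flow lines}

Call a sequence of regular points $q_i\to0$ \emph{cylindrical} if the blow-up at $q_i$, at scale $|\nabla u(q_i)|$, is the one in Lemma \ref{l:split}.

We use an estimate from \cite{CM4}, namely the summability bounds in the reduction there and the final proposition. It is proved for any rescaled MCF of finite entropy that converges to $\cC$, with no $C^2$ assumption. It gives orthogonal projections $\Pi_j$, converging to the projection $\Pi$ onto $\RR^{m+1}$, with
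\begin{equation}\label{e:CM}
\sum_j|\Pi_{j+1}-\Pi_j|+\sum_j\int_j^{j+1}\sup_{B_{2n}\cap\Sigma_\tau}|\Pi_{j+1}(\nabla H)|\,d\tau<\infty .
\end{equation}
The idea of propagating cylindricality backward along a flow line is from \cite{LZ}.

\begin{Lem}\label{l:cyl}
If $\gamma$ contains a cylindrical sequence, then (a) in Theorem \ref{t:main} holds.
\end{Lem}

\begin{proof}
Let $q_i$ be the sequence, and parametrize $\gamma$ by $t=u(\gamma)$. The cylinder that approximates the flow at $q_i$ collapses at time $t_i^*=u(q_i)+r_i^2$, where $r_i^2=\frac m2|\nabla u(q_i)|^2$. Let $q_i^*$ be the point of its axis closest to $q_i$. Then $(q_i^*,t_i^*)\to(0,0)$ and $|q_i-q_i^*|^2=(2m+o(1))r_i^2$.

The Gaussian area $F_i(r)$ of $\Sigma_{i,r}=r^{-1}(M_{t_i^*-r^2}-q_i^*)$ is nondecreasing in $r$. We have $\liminf_i F_i(r_i)\ge F(\cC)$, while $\limsup_iF_i(r_0)\to F(\cC)$ as $r_0\to0$. So, given $\epsilon>0$, there is $r_0$ such that $\Sigma_{i,r}$ is $\epsilon$-close in $C^2(B_{2n})$ to a rotation of $\cC$ for all large $i$ and all $r\in[r_i,r_0]$. Indeed, counterexamples with $r_0\to0$ would give a blow-up with constant Gaussian area $F(\cC)$ for $t\le-1$. It would be self-similar, and hence a rotation of $\cC$.

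Put $X=(\gamma-q_i^*)/\sqrt{t_i^*-t}$. With respect to $-\log(t_i^*-t)$, we have $X'=X/2-H\nn$. So $(|X|^2)'=|X|^2-2m+O(\epsilon)$, which is positive where $|X|^2=2m+1$. Hence $|X|^2\le2m+1$ backward in time from $q_i$ until $t=t_i^*-r_0^2$. Letting $i\to\infty$ gives $|\gamma(t)|^2\le(2m+1)|t|$ for all $t<0$ near $0$.

Thus $\gamma\to0$, and $\gamma/\sqrt{|t|}$ stays in $B_{2n}\cap\Sigma_\tau$. Its speed in $t$ is at most $C|t|^{-1/2}$, so $\gamma$ has finite length. The unit tangent is $-\nn$, and $d\nn/d\tau=\nabla H$ on $\Sigma_\tau$. By \eqref{e:CM}, $\Pi_j\nn(j)$ converges and $\sup_{[j,j+1]}|\Pi_{j+1}(\nn(\tau)-\nn(j))|\to0$. Since $\nn-\Pi\nn\to0$, the vector $\nn$ converges.
\end{proof}

\subsection{Flow lines along the axis}

\begin{proof}[Proof of Theorem \ref{t:main}]
It remains to prove the dichotomy. By Lemma \ref{l:cyl}, we may assume that $\gamma$ contains no cylindrical sequence.

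\smallskip
\emph{Step 1: the equation for $x$.} In case (I), every blow-up is independent of $x$, so every sequence of regular points tending to $0$ is cylindrical by Lemma \ref{l:split}. We are therefore in case (II) or (III). By (F1), a sequence with $|y|\ge c|q|$ is cylindrical, so $|y|=o(|x|)$ on $\gamma$ near $0$. In case (II) we also have
\begin{equation}\label{e:slow}
|\nabla u|\le C|x|^{N-1}\quad\text{on $\gamma$ near $0$.}
\end{equation}
Otherwise, \eqref{e:II1} would give a sequence on $\gamma$ whose blow-up is independent of $x$.

Write $x=r\omega$ with $|\omega|=1$. Change parameter by $d\xi=r^{N-2}ds$ in case (II), and by $d\xi=ds/|\log r|$ in case (III). Near $0$, we get $dx/d\xi=r(\nabla P(\omega)+E)$. Here $E\to0$ as $r\to0$, and $|E|\le Cr^\sigma$ in case (II). If $\nabla^S$ is the gradient on the unit sphere, then
\begin{equation}\label{e:polar}
(\log r)'=NP(\omega)+O(|E|),\qquad \omega'=\nabla^SP(\omega)+O(|E|).
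\end{equation}

Let $\epsilon\ne0$ be a regular value of $P$ on the sphere, and let $S_\epsilon$ be the sector $\{P(\omega)/\epsilon\ge1\}$. Choose $r_0$ so small that the box $\{|x|,|y|\le r_0\}$ misses $\gamma(0)$ and has these properties:
\begin{itemize}
\item $\gamma$ enters and leaves the box only where $r=r_0$.
\item In the box, $P(\omega)$ crosses the value $\epsilon$ only upward.
\item In the box, $(\log r)'/\epsilon\ge1$ on $S_\epsilon$.
\end{itemize}
A passage between $r=r_0/2$ and $r=r_0$ within $S_\epsilon$ increases $u$ by a fixed amount, since $|\nabla u|$ is bounded below there. So no such passage starts after some time $s_0$.

\smallskip
\emph{Step 2: convergence of secants.} Suppose (b) fails. Then $\gamma(s_i)\to0$ and $\omega(s_i)\to\omega_*$ with $\nabla P(\omega_*)\ne0$.

Suppose first that $P(\omega_*)\ge0$. The curves $x/r(s_i)$ converge, in the parameter $\xi$, to a reparametrized gradient line of $P$ from $\omega_*$. After increasing $s_i$, we may thus assume that $P(\omega_*)>0$. Take $\epsilon\in(0,P(\omega_*))$. After time $s_i$, the flow line stays in $S_\epsilon$ until $r=r_0$. This is impossible for $s_i>s_0$.

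So $P(\omega_*)<0$, and we are in case (II). Take $\epsilon\in(P(\omega_*),0)$. Backward from $s_i$, the flow line stays in $S_\epsilon$ until $r=r_0$, and this must happen before $s_0$. Hence $\gamma$ is in the box and in $S_\epsilon$ for all $s\ge s_0$. It follows that $r$ decays exponentially in $\xi$. By \eqref{e:slow}, $\gamma$ has finite length.

To see that $\omega$ converges, we argue as in \cite{HT}. Choose $c>0$ with $|E|^2\le Ce^{-c\xi}$. Set $\Theta=|\nabla^SP(\omega)|+e^{-c\xi/2}$ and $Q=Ae^{-c\xi}-P(\omega)$. For large $A$, \eqref{e:polar} gives $Q'\le-\Theta^2/4$, so $Q$ decreases to a limit $Q_\infty$. The {\L}ojasiewicz inequality for $P$ on the sphere gives $(Q-Q_\infty)^\vartheta\le C\Theta$ for large $\xi$ and some $\vartheta\in[\frac12,1)$. Therefore
\[
|\omega'|\le C\Theta\le-C\left((Q-Q_\infty)^{1-\vartheta}\right)'
\]
is integrable. So $\omega\to\omega_\infty$ with $P(\omega_\infty)<0$, and
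\[
r^{1-N}\nabla_xu\to b=\nabla P(\omega_\infty)\ne0\quad\text{along }\gamma .
\]

\emph{Step 3: convergence of tangents.} By \eqref{e:slow}, $\mu=\limsup r^{1-N}|\nabla_yu|$ is finite. It suffices to show that $\mu=0$, so suppose not. Blow up at scale $r^{N-1}$ along a sequence on $\gamma$ that realizes $\mu$. By \eqref{e:II1}, the blow-up is $u_\infty=\langle b,x\rangle+f(y)$. The function $f$ is concave by (F2). It is real analytic, since the level sets are graphical translators.

The rescalings of $\gamma$ converge to a flow line of $u_\infty$, defined for all $s\in\RR$. Its component $y(s)$ is a gradient line of $f$ with $|\nabla f|\le\mu$, and equality holds at $s=0$. By concavity, $|\nabla f(y(s))|$ is nonincreasing, so it is constant for $s\le0$. Hence $\Hess_f(\nabla f)=0$ there, and $y(s)$ traces a half-line on which $f$ is affine. By analyticity, $f$ is affine on the whole line. So a level set of $u_\infty$ contains a $k$-plane. Since $u_\infty$ has no critical points, this contradicts Lemma \ref{l:split}.
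\end{proof}

\begin{proof}[Proof of Theorem \ref{t:R4}]
Let $K$ be the limit set of $\gamma$. By (F3), $p$ has a neighborhood $U$ where $k\le2$ at all critical points. If (a) holds at some point of $K$, we are done. So assume that (b) holds at every $q\in K\cap U$.

A nonzero binary form vanishes on finitely many lines, so each $Z_q$ is a finite union of rays. Hence there is $\rho(q)>0$ so that $\gamma\cap B_{\rho(q)}(q)$ lies in finitely many disjoint open cones with vertex $q$, each of angular diameter less than $\pi/6$.

Suppose that $K\ne\{p\}$. By the Baire category theorem, there are $a\in K$ and $\rho<\frac12\operatorname{diam}K$ so that $B_{2\rho}(a)\subset U$ and the points with $\rho(q)>4\rho$ are dense in $K\cap B_{2\rho}(a)$. Take arbitrarily late arcs of $\gamma$ that start at points tending to $a$ and end when they first leave $B_\rho(a)$. Along a subsequence, their endpoints tend to some $b$ with $|a-b|=\rho$.

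Each arc contains a point equidistant from $a$ and $b$. A limit $q'\in K$ of these points has $|q'-a|=|q'-b|\le\rho$, so the angle between $a-q'$ and $b-q'$ is at least $\pi/3$. Choose $q\in K$ very close to $q'$ with $\rho(q)>4\rho$. Each arc lies in a single cone at $q$, so the angle between $a-q$ and $b-q$ is at most $\pi/6$. This is a contradiction.

Thus $\gamma\to p$. The accumulation set of the secants is connected and lies in the finite set of unit vectors in $Z_p$. So the secants converge.
\end{proof}

\section{Holomorphic tubes}\label{s:tube}

In this section and the next, $k\ge1$ and $v=O(e^{-c\tau})$ in (F4).

\subsection{The equation for the slices}

Fix $y_*>0$ so that $u\le|x|^2-|y|^2/4m$ for $|x|,|y|\le y_*$. The \emph{slice} over $x$ at time $t$ is $\{y:|y|\le y_*,\ u(x,y)\ge t\}$. It is close to the origin when $x$ and $t$ are small.

Suppose the slices are smooth convex bodies with support function $h(x,\theta,t)$, $\theta\in\Sp^m$, and that the matrix $\cR=\nabla_\theta^2h+h\,\mathrm{Id}$ is positive. Write $\cR^{\alpha\beta}$ for its inverse. Latin indices refer to $x$ and Greek indices to $\theta$. The level set is parametrized by $(x,\nabla_\theta h+h\theta)$ and has normal $(-\nabla_xh,\theta)$. In the frame $(e_i,h_i\theta)$, $(0,e_\alpha)$, the metric has diagonal blocks $g_{ij}=\delta_{ij}+h_ih_j$ and $\delta_{\alpha\beta}$, and no cross terms. Up to the factor $(1+|\nabla_xh|^2)^{-1/2}$, the diagonal blocks of the second fundamental form are $-h_{ij}+\cR^{\alpha\beta}h_{i\alpha}h_{j\beta}$ and $\cR^{\alpha\beta}$. Therefore
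\begin{equation}\label{e:h}
h_t=g^{ij}\left(h_{ij}-\cR^{\alpha\beta}h_{i\alpha}h_{j\beta}\right)-\operatorname{tr}\cR^{-1},\qquad \nabla u=\frac{(-\nabla_xh,\theta)}{h_t}.
\end{equation}

Set $\rho=\sqrt{2m|t|}$ and write
\[
h=\langle c(x,t),\theta\rangle+\rho\,(1+w),
\]
where $w$ is orthogonal to the linear functions of $\theta$. Put $B_i=\partial_ic$, $W=(w,B)$ and $\cD=e^{-\tau/2}\nabla_x$. Then
\[
h_i=\langle B_i,\theta\rangle+\sqrt{2m}\,\cD_iw,\qquad \rho\,h_{ij}=\sqrt{2m}\,\langle\cD_iB_j,\theta\rangle+2m\,\cD_i\cD_jw .
\]
Let $\pi_1$ be the projection onto the linear functions. Equation \eqref{e:h} becomes
\begin{equation}\label{e:sys}
w_\tau=w+\tfrac1{2m}\Delta_\theta w+(1-\pi_1)\cQ,\qquad \langle\partial_\tau B_i,\theta\rangle=\sqrt{2m}\,\cD_i\,\pi_1\cQ .
\end{equation}
Here $\cQ$ is a holomorphic function of $W,\cD W,\cD^2W$ and their $\theta$-derivatives of order at most two. It vanishes at $0$, and its linear part involves only $\cD W$ and $\cD^2W$.

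Fix $\alpha\in(0,1)$. At a given $x$ and $\tau$, let $\|W\|=\|w\|_{C^{2,\alpha}(\Sp^m)}+|B|$. For a time interval $I$, let $\|W\|_I$ be the sum of the uniform parabolic H\"older norms of $w$ in $C^{2+\alpha,1+\alpha/2}(\Sp^m\times I)$ and of $B$ in $C^{1+\alpha/2}(I)$. Functions may take complex values.

For a small $\kappa>0$, to be fixed in the next proof, define on $\CC^k$
\[
[z]=|\operatorname{Re}z|+\kappa^{-1}|\operatorname{Im}z|,\qquad D(d)=\{[z]<d\}.
\]
We say that the flow is a \emph{tube over} $D(d)$, at a time or on an interval, if the slices over $|x|<d$ are as above and $h$ extends holomorphically in $x$ to $D(d)$, with values in the corresponding H\"older space. On an interval, \eqref{e:sys} then holds on $D(d)$ by the identity theorem.

\subsection{Propagation}

The next proposition says that a tube loses only a bounded number of parabolic units of its domain in unit rescaled time. The proof uses Angenent's parameter trick, \cite{An}.

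\begin{Pro}\label{p:prop}
There is $\kappa>0$ so that, for each $\epsilon>0$, there are $\epsilon_1,R_1>0$ with the following property. Suppose that $d,1/j\le\epsilon_1$, and that at $\tau=j$ the flow is a tube over $D(d)$ with $\|W\|\le\epsilon_1$. Then on $[j,j+1]$ it is a tube over $D(d-R_1e^{-j/2})$ with $\|W\|_{[j,j+1]}\le\epsilon$.

Moreover, for each $R$ and all large $j$, the flow at $\tau=j$ is a tube over $D(Re^{-j/2})$ with $\|W\|\le\epsilon$.
\end{Pro}

\begin{proof}
Rescale so that $t\in[-1,-1/e]$, and let $R=de^{j/2}>R_1$. Put $c_0=c(\cdot,-1)$ and $\psi=h-\langle c_0,\theta\rangle-\rho$.

We claim that if $\epsilon_1$ is small and $R_1$ is large, then $\psi$ is defined, and as small as we like in $C^4$, for real $|x|\le R-R_1/4$ and all these times. If not, blow up at the points $(x,c_0(x))$ of a sequence of counterexamples. The limit at time $-1$ is the round cylinder, so the limit is the shrinking cylinder by Lemma \ref{l:split}. The convergence is smooth for $t\le-1/e$, and later slices lie inside the initial ones. This gives a contradiction.

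By \eqref{e:h},
\[
\psi_t=L_0\psi+E[\psi],\qquad L_0=\Delta_x+\rho^{-2}(\Delta_\theta+m).
\]
Here $E$ is holomorphic in $\nabla c_0$, $\nabla^2c_0$ and the two-jet of $\psi$. It equals $\langle\Delta c_0,\theta\rangle$ plus terms that are at least quadratic. Let $\chi(x)$ be a cutoff with bounded derivatives that is one on $B_{R-R_1/2}$ and is supported in $B_{R-R_1/4}$. Then $\tilde\psi=\chi\psi$ satisfies
\begin{equation}\label{e:cut}
\tilde\psi_t=L_0\tilde\psi+\chi E[\tilde\psi]+G\qquad\text{on }\RR^k\times\Sp^m\times[-1,-1/e],
\end{equation}
where $G$ is small in $C^{\alpha,\alpha/2}$ and vanishes on $B_{R-R_1/2}$.

Let $\phi$ be a mollification of $(R-|x|-\frac34R_1)_+$ at unit scale. It satisfies $|\nabla\phi|\le1$, has bounded higher derivatives, and is supported in $B_{R-R_1/2}$. Consider
\[
z_\lambda(x)=x+\lambda\phi(x),\qquad \lambda\in\Gamma=\{\lambda\in\CC^k:[\lambda]<1,\ |\operatorname{Re}\lambda|<\kappa\}.
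\]
Where $\phi>0$, we have $z_\lambda(x)\in D(R-R_1/2)$.

For real $\lambda$, the function $\tilde\psi\circ z_\lambda$ solves \eqref{e:cut} with two changes: $\nabla_x$ is replaced by $(\mathrm{Id}+\nabla\phi\otimes\lambda)^{-1}\nabla_x$, and the derivatives of $c_0$ are evaluated at $z_\lambda$. The functions $\chi$ and $G$ do not change. This equation and its initial data make sense for all $\lambda\in\Gamma$, and they depend holomorphically on $\lambda$. By the Cauchy estimates, the data are uniformly small. The linear operator differs from $L_0$ by $O(\kappa)$, as a map from $C^{2+\alpha,1+\alpha/2}$ to $C^{\alpha,\alpha/2}$.

Fix $\kappa$ small. The Schauder estimates for $\partial_t-L_0$ and the contraction mapping theorem give a unique small solution $\psi^\lambda$. It is holomorphic in $\lambda$, and its norm tends to zero with the data, uniformly in $R$. For real $\lambda$, uniqueness gives $\psi^\lambda=\tilde\psi\circ z_\lambda$.

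For each $x$ with $\phi(x)>0$, the map $x+\lambda\phi(x)\mapsto\psi^\lambda(x,\cdot,\cdot)$ is therefore a holomorphic extension of $\psi$ to $x+\phi(x)\Gamma$. These sets are convex and invariant under conjugation, so the extensions agree on overlaps. They cover $D(R-R_1+1/\kappa)$ when $R_1$ is large. The Cauchy estimates now give the bound on $W$.

For the last claim, use the preceding time step and a fixed large $R$. Take $c_0=0$ and $z_\lambda=x+\lambda\phi(x)(t+1)/(1-1/e)$. The initial data are now evaluated only at real points. The equation gains a first order term with coefficients bounded in terms of $R$, so the linear problem is still uniquely solvable, with bounds depending on $R$. Since $\Sigma_\tau\to\cC$, the data tend to zero as $j\to\infty$, and the same argument applies.
\end{proof}

\begin{Pro}\label{p:start}
There is $\eta\in(0,\frac1{12})$ so that, for all large $j$, the flow at $\tau=j$ is a tube over $D(2r_j)$ with $\|W\|\le e^{-\eta j}$, where $r_j=e^{-j/2+3\eta j}$.
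\end{Pro}

\begin{proof}
Measure lengths at time $j$ in units of $e^{-j/2}$. Suppose that the flow is a tube over $D(R)$ with $\|W\|\le1$ and $R$ large. On the real unit ball, $\|W\|\le Ce^{-cj}$ by (F4). The function $\log\|W\|$ is plurisubharmonic. The two-constants theorem on complexified real lines gives $\|W\|\le e^{-cj}$ on a complex ball of fixed radius, with a smaller $c$. Applying it again on complex lines through the origin gives
\begin{equation}\label{e:two}
\|W\|\le e^{-cj/\log R}\ \text{ on }D(3R/4),\qquad \|W\|\le e^{-cj}\ \text{ on }D(\sqrt R),
\end{equation}
with $c>0$ independent of $R$ and $j$.

Take $\epsilon_1$ and $R_1$ from Proposition \ref{p:prop} with $\epsilon=1$. Choose $c'\in(0,\log1.2)$ so that the first bound in \eqref{e:two} is at most $\epsilon_1$ when $\log R\le c'j$. For such $R\ge50R_1$, Proposition \ref{p:prop} gives a tube at time $j+1$ with $\|W\|\le1$, over
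\[
D\left(\sqrt e\,(3R/4-R_1)\right)\supset D(1.2R).
\]
The last claim of Proposition \ref{p:prop} starts the induction. So we can take $R=e^{c'j}$ for all large $j$, and the second bound in \eqref{e:two} finishes the proof.
\end{proof}

\section{The frequency}\label{s:freq}

\subsection{The maximal tubes}

Fix a large $j_0$. Constants in the estimates of this subsection and the next do not depend on $j_0$ or $j$. Note that $e^{-\eta j}\le r_j^{2\eta}$.

Set $d_{j_0}=r_{j_0}$. Suppose that $d_j\ge r_j$, and that at time $j$ the flow is a tube over $D(d_j)$ with $\|W\|\le d_j^\eta$. Proposition \ref{p:prop} continues the tube to time $j+1$. Let $d_{j+1}$ be the largest $d\le(1-j^{-2})d_j$ such that $\|W(\cdot,j+1)\|\le d^\eta$ on $D(d)$. Proposition \ref{p:start} gives $d_{j+1}\ge r_{j+1}$, so the induction continues.

Call $j$ \emph{active} if $d_j<(1-(j-1)^{-2})d_{j-1}$. In that case, $\sup_{D(d_j)}\|W(\cdot,j)\|=d_j^\eta$.

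Set
\[
\delta_j=e^{-j/2+\eta j},\quad \ell_j=\lceil e^{\eta j}\rceil,\quad \langle z\rangle_j=\max\{[z],r_j\},\quad D_j=D\left((1-\tfrac12j^{-2})d_j\right).
\]
For a function $\varphi\ge0$, let $\varphi^*(z)$ be its supremum over the ball of radius $C\ell_j\delta_j$ about $z$. The constant $C$ will be enlarged finitely many times. Since $\ell_j\delta_j\le2e^{-\eta j}r_j\ll j^{-2}d_j$, every estimate stated on $D_j$ also holds on these balls.

Write \eqref{e:sys} as $W_\tau=\cA W+\cN(W)$, where $\cA(w,B)=(w+\frac1{2m}\Delta_\theta w,0)$. In this system we treat $B$ as an independent unknown. Let $\pi W$ be the average of $w$, identified with the pair $(\pi W,0)$, and put $W^\perp=W-\pi W$. On constants, $\cA$ has eigenvalue $1$. On the remaining modes of $w$, its eigenvalues are at most $-1/m$.

For a source $G$ on $I\subset[j,\infty)$, let $|G|_I$ be the $C^{\alpha,\alpha/2}$ norm of its $w$-component plus the $C^{\alpha/2}$ norm of $e^{(\tau-j)/2}$ times its $B$-component. Schauder theory on $\Sp^m$ gives two estimates for $V_\tau=\cA V+G$:
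\begin{enumerate}
\item[(L1)] On $I=[j,j+1]$, we have $\|V\|_I\le C(\|V(j)\|+|G|_I)$.
\item[(L2)] On $I=[j,\infty)$, there is a unique bounded solution with prescribed $V(j)^\perp$, and $\|V\|_I\le C(\|V(j)^\perp\|+|G|_I)$.
\end{enumerate}
In (L2), the constant mode is $\pi V(\tau)=-\int_\tau^\infty e^{\tau-s}\pi G\,ds$.

Suppose that $V$ and $V'$ are holomorphic in $z$ and have norm at most a small $\epsilon$ on the ball $B_{\delta_j}(z)$. By the Cauchy estimates, each $\cD$ gains a factor $Ce^{-\eta j}e^{-(\tau-j)/2}$. The structure of \eqref{e:sys} then gives
\begin{equation}\label{e:lip}
|\cN(V)-\cN(V')|_I(z)\le C(\epsilon+e^{-\eta j})\sup_{B_{\delta_j}(z)}\|V-V'\|_I .
\end{equation}
Also, the $B$-component of $\cN(V)$ is at most $Ce^{-\eta j}$. We take $\epsilon$ small and $j_0$ large, so that the constant in \eqref{e:lip}, times those in (L1) and (L2), is at most $\frac12$.

The supremum in \eqref{e:lip} is removed by \emph{absorption}. If $0\le\varphi\le1$ and $\varphi(z)\le\zeta(z)+\frac12\sup_{B_{\delta_j}(z)}\varphi$, then iterating $\ell_j$ times gives $\varphi\le2\zeta^*+2^{-\ell_j}$.

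\begin{Lem}\label{l:apriori}
On $D_j$, we have $\|W\|_{[j,j+1]}\le C\langle z\rangle_j^\eta$ and $\|W(j+1)^\perp\|\le C\langle z\rangle_j^{2\eta}$.
\end{Lem}

\begin{proof}
On each punctured complex line through $0$, the function $\log\|W(z,j)\|-\eta\log|z|$ is subharmonic. It is bounded above by a constant on $\partial D(r_j)$ and on $\partial D(d_j)$. So $\|W(z,j)\|\le C\langle z\rangle_j^\eta$ on $D(d_j)$. Proposition \ref{p:prop} makes $W$ small on $[j,j+1]$. Now (L1), \eqref{e:lip} and absorption give the first bound.

For the second, let $i\in[j_0,j]$ be the largest index with $[z]\le r_i$. Then $r_i\le C\langle z\rangle_j$, and $\|W(z,i)\|\le e^{-\eta i}\le r_i^{2\eta}$. For $i\le l\le j$, the first bound and \eqref{e:lip} give $|\cN(W)|_{[l,l+1]}(z)\le Cr_i^{2\eta}$. Since the nonconstant modes of $w$ are exponentially stable, they stay bounded by $Cr_i^{2\eta}$. The total change of $B$ is at most $C\sum_{l\ge i}e^{-\eta l}\le Cr_i^{2\eta}$.
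\end{proof}

\subsection{Predicting the singular time}

We compare $W$ with an almost exact solution whose slices all disappear at time $0$. It comes from the Lyapunov--Perron iteration. This iteration loses derivatives in $z$, so we stop it once the error is extremely small, as in averaging theory for analytic systems, \cite{Ne}.

\begin{Pro}\label{p:pred}
For $j>j_0$, there are holomorphic functions $f_j$ on $D_{j-1}$, real at real points, so that
\begin{align}
\|2e^{-j}W(j)-f_j\|&\le Ce^{-j}\langle z\rangle_{j-1}^{2\eta}&&\text{on }D_{j-1},\label{e:f1}\\
|f_{j+1}-f_j|&\le Cd_j^\eta\,|f_j|^*+C2^{-\ell_j}&&\text{on }D_j.\label{e:f2}
\end{align}
\end{Pro}

\begin{proof}
Set $V^0=0$. Let $V^{l+1}$ be the bounded solution on $I=[j,\infty)$ of
\[
V_\tau=\cA V+\cN(V^l),\qquad V(j)^\perp=W(j)^\perp .
\]
By (L2), \eqref{e:lip} and induction, $\|V^l\|_I\le C\|W(j)^\perp\|^*$ and $\|V^{l+1}-V^l\|_I\le2^{-l}$ for $l\le\ell_j$. Each step costs $\delta_j$ of the domain. So $\bar W_j=V^{\ell_j}$ is holomorphic and solves \eqref{e:sys} up to an error $C2^{-\ell_j}$. By Lemma \ref{l:apriori}, its norm is at most $C\langle z\rangle_{j-1}^{2\eta}$.

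The difference $Y=W-\bar W_j$ is constant in $\theta$ at time $j$, with zero $B$-component. Call this constant $g_j$, and set $f_j=2e^{-j}g_j$. Then \eqref{e:f1} holds.

On $D_j$, the functions $W$, $\bar W_j$ and $\bar W_{j+1}$ have norm at most $Cd_j^\eta$. By (L1), \eqref{e:lip} and absorption,
\[
\|Y\|_{[j,j+1]}\le C|g_j|^*+C2^{-\ell_j}.
\]
Let $E=d_j^\eta|g_j|^*+2^{-\ell_j}$. Inserting this bound into \eqref{e:lip}, and applying (L1) to $Y-e^{\tau-j}g_j$, gives
\begin{equation}\label{e:Y}
\|Y(j+1)-e\,g_j\|\le CE .
\end{equation}
In particular, $\|(\bar W_{j+1}-\bar W_j)(j+1)^\perp\|=\|Y(j+1)^\perp\|\le CE$. Both $\bar W_j$ and $\bar W_{j+1}$ are bounded on $[j+1,\infty)$ and solve \eqref{e:sys} up to $C2^{-\ell_j}$. So (L2), \eqref{e:lip} and absorption give $\|\bar W_{j+1}-\bar W_j\|_{[j+1,\infty)}\le CE$. Since
\[
g_{j+1}=\pi Y(j+1)+\pi(\bar W_j-\bar W_{j+1})(j+1),
\]
equation \eqref{e:Y} gives $|g_{j+1}-e\,g_j|\le CE$. This implies \eqref{e:f2}.
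\end{proof}

Put $\mu_j=e^{-j}d_j^\eta$. By \eqref{e:f1}, we have
\begin{equation}\label{e:size}
\sup_{D(d_j)}|f_j|\le3\mu_j\ \text{ for all }j>j_0,\qquad \sup_{D(d_j)}|f_j|\ge\mu_j\ \text{ for active }j .
\end{equation}

\subsection{Strong unique continuation}

\begin{Thm}\label{t:ucp}
Either $\inf_jd_j>0$, or there are $\sigma\in(0,\eta/4)$ and a nonzero real homogeneous polynomial $P$ of degree $N\ge3$ with
\begin{equation}\label{e:ucp}
C^{-1}e^{-j}\le d_j^{N-\eta}\le Ce^{-j},\qquad |f_j-P|\le Cd_j^{N+\sigma}\ \text{ on }D(d_j).
\end{equation}
\end{Thm}

The key point is the next lemma, which rules out infinite order vanishing.

\begin{Lem}\label{l:freq}
If $d_j\to0$, then $d_j\le Ce^{-cj}$ for some $c>0$.
\end{Lem}

\begin{proof}
Since $\prod(1-j^{-2})>0$, there are arbitrarily large active indices. Let $S_j(r)=\sup_{|z|\le r}|f_j|$ and $b_j=\kappa d_j/10$. Define the frequency and the logarithmic size by
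\[
\nu_j=\log_2\frac{S_j(b_j)}{S_j(b_j/2)},\qquad s_j=-\log S_j(b_j/2).
\]
By \eqref{e:size}, $s_j\ge j$ and $\nu_j\le2s_j$. By Hadamard's three circles theorem, $\log S_j$ is convex in $\log r$.

\smallskip
\emph{The initial bound.} Let $J$ be a large active index. We have $|f_J|\le1$ on $D((1+\frac14J^{-2})d_J)\subset D_{J-1}$. By \eqref{e:size}, $|f_J(z)|\ge e^{-2J}$ at some $z$ with $[z]\le d_J$. Join $0$ to $z$ by a chain of $O(\log J)$ balls, with radii proportional to the distance to the boundary of the larger domain. Each use of the three circles theorem multiplies the logarithmic size by at most a fixed constant. So there is $A$, independent of $J$, with
\[
s_J,\ \nu_J\le\Lambda:=J^A .
\]

\emph{One step.} Suppose that $j\ge J$ and $s_j\le j^{A+2}$. Let $r$ be $b_j$ or $b_j/2$. Since $S_j(2r)\le1$, convexity gives
\[
S_j(r+C\ell_j\delta_j)\le S_j(r)^{1-Ce^{-\eta j}}\le2S_j(r).
\]
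We also have $2^{-\ell_j}\le d_j^\eta S_j(r)$. Therefore \eqref{e:f2} gives $|\log S_{j+1}(r)-\log S_j(r)|\le Cd_j^\eta$. Using convexity again, to pass from $b_j$ to the smaller radius $b_{j+1}$, we get
\begin{equation}\label{e:step}
\nu_{j+1}\le\nu_j+Cd_j^\eta,\qquad s_{j+1}\le s_j+Cd_j^\eta+(\nu_j+Cd_j^\eta)\log\frac{d_j}{d_{j+1}} .
\end{equation}

\emph{The induction.} We claim that, for all $i\ge J$,
\begin{equation}\label{e:ind}
\nu_i\le2\Lambda,\qquad s_i\le2\Lambda\left(1+\log\frac{d_J}{d_i}\right).
\end{equation}
Suppose that this holds for $J\le i\le j$. Since $d_i\ge e^{-i/2}$, we get $s_i\le i^{A+2}$, so \eqref{e:step} applies to each such $i$. Since $s_i\ge i$, we also get $d_i\le e\,d_J\,e^{-i/2\Lambda}$. Hence
\[
C\sum_{i=J}^jd_i^\eta\le C'd_J^\eta\Lambda\le\Lambda ,
\]
because $C'$ is independent of $J$ and $d_J$ is small. Summing \eqref{e:step} gives \eqref{e:ind} for $j+1$. This proves the claim, and with it $d_i\le e^{1-i/2\Lambda}$ for all $i\ge J$.
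\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ucp}]
Suppose that $d_j\to0$. By Lemma \ref{l:freq}, $\sum d_j^s<\infty$ for every $s>0$, and
\[
N_*=\liminf_{j\to\infty}\frac{\log\mu_j}{\log d_j}
\]
is finite. Since $d_j\ge r_j$, we have $N_*>2$. Let $N=\lfloor N_*\rfloor$, and choose $\sigma\in(0,\eta/4)$ with $N_*+\sigma<N+1$. By \eqref{e:f2} and \eqref{e:size}, the increments $e_i=f_{i+1}-f_i$ satisfy $|e_i|\le Cd_i^{N_*+2\sigma}$ on $D_i$.

Let $T$ denote the Taylor polynomial of degree $N$ at $0$. On $D(d_j)$, the Cauchy estimates give
\begin{align*}
\sum_{i\ge j}|Te_i|&\le C\sum_{i\ge j}d_i^{N_*+2\sigma}(d_j/d_i)^N\le Cd_j^{N_*+\sigma},\\
\sum_{i<j}|e_i-Te_i|&\le C\sum_{i<j}d_i^{N_*+2\sigma}(d_j/d_i)^{N+1}\le Cd_j^{N_*+\sigma}.
\end{align*}
So $Tf_j$ converges to a real polynomial $P$ of degree at most $N$, and
\[
|f_j-P|\le Cd_j^{N_*+\sigma}\quad\text{on }D(d_j).
\]
By \eqref{e:size} and the definition of $N_*$, the polynomial $P$ has no terms of degree less than $N_*$.

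Fix $s>0$. If $j$ is large and not active, then $\mu_j/d_j^s\le\mu_{j-1}/d_{j-1}^s$. So a bound $\mu_j\le Cd_j^s$ at the active indices implies such a bound at all indices. If $P=0$, then \eqref{e:size} gives this with $s=N_*+\sigma$, contradicting the definition of $N_*$. Hence $P\ne0$, so $N=N_*\ge3$ and $P$ is homogeneous. The same observation with $s=N$ gives $\mu_j\le Cd_j^N$. The first bound in \eqref{e:size} gives $\mu_j\ge C^{-1}d_j^N$.
\end{proof}

\section{Proving Theorem \ref{t:struct}}\label{s:proof}

\subsection{A maximum principle}

So far we control $u$ only where the level sets are tubes. The next lemma carries this control into the solid tube, through any singularities that it contains.

\begin{Lem}\label{l:mp}
Let $\cU$ be the union of the slices at time $t$ over $|x-x_0|\le\delta$, where $x_0$, $\delta$ and $t$ are small. Suppose that $|\nabla u|\le\rho\le\delta$ on $\cU$. Given a smooth vector field $T$ and a smooth function $G$, set
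\[
\Psi=\langle T,\nabla u\rangle-G,\qquad \Lambda=\sup_\cU\left(|\nabla G|+\rho|\nabla^2G|+\rho|\nabla T|+\rho^2|\nabla^2T|\right).
\]
Then, on the slice over $x_0$,
\[
|\Psi|\le\sup_{\partial\cU\cap\{u=t\}}|\Psi|+C\rho\Lambda+C\frac\rho\delta\sup_\cU|\Psi| ,
\]
where $C$ depends only on $n$ and $\sup|\Hess_u|$.
\end{Lem}

\begin{proof}
At regular points, let $a$ be the projection orthogonal to $\nabla u$, so that $a^{ij}u_{ij}=-1$. The linearization of this equation is
\[
\cL\varphi=a^{ij}\varphi_{ij}-2|\nabla u|^{-2}\Hess_u(\nabla u,a\nabla\varphi).
\]
Its drift is at most $C/|\nabla u|$, and $\cL u_l=0$ for every coordinate $l$. Consequently,
\[
\cL|\nabla u|=\frac{a^{ij}a^{lq}u_{il}u_{jq}}{|\nabla u|}\ge\frac1{n|\nabla u|},\qquad |\cL\Psi|\le\frac{C\Lambda}{|\nabla u|}.
\]
Let $\mu=\sup_\cU|\Psi|$, and consider
\[
\Phi=\pm\Psi-\mu\frac{|x-x_0|^2}{\delta^2}+\Lambda'|\nabla u|,\qquad \Lambda'>C(\Lambda+\mu/\delta).
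\]
At regular points, $\cL\Phi>0$, so $\Phi$ has no local maximum there. At a critical point $q$, the gradient of $u$ is differentiable by (F1). Thus
\[
\Phi(q+\xi)+\Phi(q-\xi)-2\Phi(q)=2\Lambda'|\Hess_u(q)\,\xi|+o(|\xi|).
\]
Since $\Hess_u(q)\ne0$, there is no local maximum at $q$ either. So the maximum of $\Phi$ is on $\partial\cU$. Where $|x-x_0|=\delta$, we have $\Phi\le\Lambda'\rho$. The lemma follows.
\end{proof}

\subsection{Exponential convergence}

If $k=0$, then (I) follows from (F1). Suppose now that $k\ge1$ and $v=O(e^{-c\tau})$.

Call $q=(x,y)$ a \emph{tube point} if $u(q)=-e^{-\tau}$ with $\tau\in[j,j+1)$ and $|x|\le d_j/8$. At such a point, \eqref{e:h} and Lemma \ref{l:apriori} give
\[
\rho\,h_t=-m+O(\langle x\rangle_j^\eta),\qquad |\nabla_xh|\le C\langle x\rangle_j^\eta .
\]
Moreover, $r_j\le C|u|^{1/4}\le C|q|^{1/2}$. Hence, at tube points,
\begin{equation}\label{e:tubept}
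C^{-1}|u|\le|\nabla u|^2\le C|u|,\qquad |\nabla_xu|\le C|q|^{\eta/2}|\nabla u| .
\end{equation}

Suppose first that $d_\infty=\inf d_j>0$. Then the flow is a tube over $D(d_\infty)$ for all large $\tau$, and $|\partial_\tau c|\le Ce^{-\tau/2}$ on $D(d_\infty/2)$. So $c(\cdot,t)$ converges uniformly to a holomorphic map $c$, and the slice over each $x$ shrinks to $c(x)$ at $t=0$. Near $0$, the function $u$ attains its maximum $0$ on the graph of $c$, and all other points are tube points. This is (I).

Suppose next that \eqref{e:ucp} holds. Write $d=d_j$, and let $\cU_j$ be the union of the slices at $\tau=j$ over $|x|\le d/2$. By \eqref{e:tubept}, whose proof applies over this ball, and by the Hessian bound,
\[
|u|\le Cd^{N-\eta},\qquad |\nabla u|\le\rho_j:=Ce^{-j/2}\quad\text{on }\cU_j .
\]
Note that $\rho_j^2\le Cd^{N-\eta}$ and $\rho_j/d\le Cd^{1/4}$.

By Lemma \ref{l:apriori}, \eqref{e:f1} and \eqref{e:ucp}, on $D(d)$ we have
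\[
|B(\cdot,j)|\le Cd^{2\eta},\qquad \|2e^{-j}w(\cdot,j)-P\|_{C^{2,\alpha}(\Sp^m)}\le Cd^{N+\sigma}.
\]
Let $T_i=(e_i,B_i(x,j))$ and $\Psi_i=\langle T_i,\nabla u\rangle-\partial_iP$. On the level set that bounds $\cU_j$, equation \eqref{e:h} and the Cauchy estimates give
\[
\langle T_i,\nabla u\rangle=-\frac{\rho\,w_i}{h_t}=2e^{-j}w_i\,(1+O(d^\eta))=\partial_iP+O(d^{N-1+\sigma}).
\]
The constant in Lemma \ref{l:mp}, for $T_i$ and $G=\partial_iP$, satisfies $\Lambda\le C(d^{N-2}+\rho_jd^{2\eta-1})$. So $\rho_j\Lambda\le Cd^{N-1+\eta}$. We also have $|\Psi_i|\le C\rho_j$ on $\cU_j$. Applying the lemma twice, with $\delta=d/8$, gives
\begin{equation}\label{e:solid}
|\Psi_i|\le Cd^{N-1+\sigma}+C\rho_j^3/d^2\le Cd^{N-1+\sigma}\quad\text{on }\cU_j\cap\{|x|\le d/4\}.
\end{equation}

Now let $q\ne0$ be close to $0$. If $q$ is a tube point, then \eqref{e:ucp} and \eqref{e:tubept} give
\[
|x|^{N-1}\le C|u|^{2/3}\le C|q|^{1/3}|\nabla u| .
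\]
So \eqref{e:II1} and \eqref{e:II2} follow from \eqref{e:tubept}.

If $q$ is not a tube point, then $x\ne0$, because the slices over $0$ shrink to the origin. Let $j$ be the largest index with $|x|\le d_j/8$. Then $u(q)\ge-e^{-j}$, so $q\in\cU_j$. By \eqref{e:ucp}, $|x|$ is comparable to $d_j$. Now \eqref{e:II1} follows from \eqref{e:solid} and $|B|\le Cd_j^{2\eta}$, while \eqref{e:II2} follows from $|u|\le Cd_j^{N-\eta}$. This is (II).

\subsection{Slow convergence}

Finally, suppose that \eqref{e:normal} holds. Fix a large $R$, and let $\cU_r$ be the union of the slices at time $-r^2$ over $|x|\le3Rr$. By (F1), when $r$ is small depending on $R$, we have
\[
\{|x|\le3Rr,\ |y|\le r\}\subset\cU_r\subset\{|x|,|y|\le3Rr\},
\]
and $|\nabla u|\le Cr$ on $\cU_r$, with $C$ independent of $R$. Differentiating \eqref{e:normal} gives
\begin{equation}\label{e:bdry}
\nabla_xu=\frac{\nabla P(x)+o(r)}{|\log r|}\quad\text{on }\partial\cU_r\cap\{u=-r^2\}.
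\end{equation}

Let $\mu(r)=\sup_{|x|,|y|\le r}|\nabla_xu|$. Apply Lemma \ref{l:mp} twice, with $T=e_i$, $G=0$ and $\delta=Rr$. This gives
\[
\mu(r)\le C_R\,\frac r{|\log r|}+CR^{-2}\mu(3Rr).
\]
Iterating this for one large value of $R$ shows that $\mu(r)\le Cr/|\log r|$.

Now let $R$ be any large number. Apply Lemma \ref{l:mp} once more, with $G=\partial_iP/|\log r|$ and $\delta=Rr$. Here $\Lambda\le C/|\log r|$ and $\sup|\Psi|\le CRr/|\log r|$. Using \eqref{e:bdry}, we get for small $r$ that
\[
\left|\nabla_xu-\frac{\nabla P(x)}{|\log r|}\right|\le\frac{Cr}{|\log r|}\quad\text{on }\{|x|\le Rr,\ |y|\le r\},
\]
with $C$ independent of $R$. Given $q$ with $|y|\le|x|/R$, take $r=|x|/R$. Since $R$ is arbitrary, \eqref{e:III} follows. This completes the proof of Theorem \ref{t:struct}.\qed

\begin{thebibliography}{CM4}

\bibitem[AAG]{AAG} S. Altschuler, S. Angenent and Y. Giga, Mean curvature flow through singularities for surfaces of rotation, J. Geom. Anal. 5 (1995).

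\bibitem[An]{An} S. Angenent, Nonlinear analytic semiflows, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990).

\bibitem[AV]{AV} S. Angenent and J. Vel\'azquez, Degenerate neckpinches in mean curvature flow, J. Reine Angew. Math. 482 (1997).

\bibitem[A]{A} V. I. Arnold, Arnold's problems, Springer, 2004.

\bibitem[CM1]{CM1} T. H. Colding and W. P. Minicozzi II, Uniqueness of blowups and {\L}ojasiewicz inequalities, Ann. of Math. 182 (2015).

\bibitem[CM2]{CM2} T. H. Colding and W. P. Minicozzi II, Differentiability of the arrival time, Comm. Pure Appl. Math. 69 (2016).

\bibitem[CM3]{CM3} T. H. Colding and W. P. Minicozzi II, Regularity of the level set flow, Comm. Pure Appl. Math. 71 (2018).

\bibitem[CM4]{CM4} T. H. Colding and W. P. Minicozzi II, Arnold--Thom gradient conjecture for the arrival time, Comm. Pure Appl. Math. 72 (2019); arXiv:1712.05381.

\bibitem[DHS]{DHS} J. M. Daniels-Holgate, O. Hershkovits and G. Sz\'ekelyhidi, Generic mean curvature flow has finitely many singularities, arXiv:2610.12763.

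\bibitem[GH]{GH} M. Gage and R. Hamilton, The heat equation shrinking convex plane curves, J. Differential Geom. 23 (1986).

\bibitem[HK]{HK} R. Haslhofer and B. Kleiner, Mean curvature flow of mean convex hypersurfaces, Comm. Pure Appl. Math. 70 (2017).

\bibitem[HT]{HT} S.-Z. Huang and P. Tak\'a\v c, Convergence in gradient-like systems which are asymptotically autonomous and analytic, Nonlinear Anal. 46 (2001).

\bibitem[HZ]{HZ} Y. Huang and X. Zhao, On the rate of convergence of cylindrical singularity in mean curvature flow, arXiv:2510.23499.

\bibitem[H1]{H1} G. Huisken, Flow by mean curvature of convex surfaces into spheres, J. Differential Geom. 20 (1984).

\bibitem[H2]{H2} G. Huisken, Asymptotic behavior for singularities of the mean curvature flow, J. Differential Geom. 31 (1990).

\bibitem[KMP]{KMP} K. Kurdyka, T. Mostowski and A. Parusi\'nski, Proof of the gradient conjecture of R. Thom, Ann. of Math. 152 (2000).

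\bibitem[LZ]{LZ} T.-K. Lee and J. Zhu, Arnold--Thom conjecture for the arrival time of surfaces, Duke Math. J.; arXiv:2405.19064.

\bibitem[L]{L} S. {\L}ojasiewicz, Ensembles semi-analytiques, IHES notes, 1965.

\bibitem[Ne]{Ne} A. Neishtadt, The separation of motions in systems with rapidly rotating phase, J. Appl. Math. Mech. 48 (1984).

\bibitem[St]{St} A. Stone, A density function and the structure of singularities of the mean curvature flow, Calc. Var. Partial Differential Equations 2 (1994).

\bibitem[SWX]{SWX} A. Sun, Z. Wang and J. Xue, Regularity of cylindrical singular sets of mean curvature flow, arXiv:2509.01707.

\bibitem[SX]{SX} A. Sun and J. Xue, Generic mean curvature flows with cylindrical singularities, arXiv:2210.00419.

\bibitem[Ts]{Ts} R. Tsiamis, Mean curvature flows with prescribed singular sets, arXiv:2604.14139.

\bibitem[W1]{W1} B. White, Evolution of curves and surfaces by mean curvature, Proceedings of the ICM, Vol. I, Beijing, 2002.

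\bibitem[W2]{W2} B. White, The nature of singularities in mean curvature flow of mean-convex sets, J. Amer. Math. Soc. 16 (2003).

\bibitem[W3]{W3} B. White, Subsequent singularities in mean-convex mean curvature flow, Calc. Var. Partial Differential Equations 54 (2015).

\bibitem[Z]{Z} L. Zeng, Finiteness of connected components of the singular set for mean curvature flow with cylindrical singularities, arXiv:2612.10428.

\end{thebibliography}

\end{document}
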